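# Complex interpolation and uniformly convex spaces with very few operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Hilbert space, every separable super-reflexive Banach lattice and, more generally, every separable quotient of a subspace of a $\theta$-Hilbertian space embeds into a uniformly convex space on which every operator is a scalar plus a compact operator.

## 1. Introduction

A Banach space $X$ has the *scalar-plus-compact property* if every bounded operator on $X$ is a compact perturbation of a multiple of the identity. We say that $X$ has this property *hereditarily* if every bounded operator from a closed subspace of $X$ into $X$ is a compact perturbation of a multiple of the inclusion. Such a space is hereditarily indecomposable in the sense of Gowers and Maurey [11]. The first infinite-dimensional space with the scalar-plus-compact property, due to Argyros and Haydon [3], is an isomorphic predual of $\ell_1$. Very recently Wang and Zhu [16] found a reflexive example, which has the property hereditarily.

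Two questions have accompanied these constructions. The first is how good the geometry of such a space can be. Casazza, Kalton, Kutzarova and Mastyło [7] used complex interpolation to obtain super-reflexive versions of Schlumprecht's space [15], and to distort Hilbert space by norms with good moduli of convexity and smoothness. Ferenczi [10] then constructed a uniformly convex hereditarily indecomposable space.

The second question is how much classical structure such a space can carry. Argyros and Felouzis [1] showed that $L_p$, $1<p<\infty$, is a quotient of a hereditarily indecomposable space. Argyros and Raikoftsalis [4] embedded every separable reflexive space into a reflexive indecomposable space. In [2] every separable uniformly convex space is embedded into a space with the scalar-plus-compact property, but that space is again a predual of $\ell_1$.

We show here that good geometry, classical subspaces and the scalar-plus-compact property can all be had together. Recall that a space is *$\theta$-Hilbertian* if it is a complex interpolation space $[U,H]_\theta$ with $H$ a Hilbert space. Our main result, Theorem 10, says that *every separable quotient of a subspace of a $\theta$-Hilbertian space embeds into a uniformly convex space with the scalar-plus-compact property, and is a quotient of a uniformly convex space which has this property hereditarily.* This applies to $\ell_2$, to $L_p$ and the Schatten classes $S_p$ for $1<p<\infty$, and, by Pisier's extrapolation theorem [14], to all separable super-reflexive lattices. For $\ell_2$ the moduli of convexity and smoothness can be given power types arbitrarily close to $2$. We know of no published example of a super-reflexive space with the scalar-plus-compact property, even without a prescribed subspace.

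The plan of Section 3 comes from [16]. The norm is a sum of seminorms given by coded chains of functionals, and the Odell–Schlumprecht distortion [13] is applied to the sequence of these seminorms. We make each seminorm uniformly convex by the interpolation step of [7, Theorem 9], and we run the construction over a general base space instead of a sequence space. In Section 4 we build a base space whose quotient map survives the construction. There we use the factorization method of [9], which was brought into this subject in [1].

## 2. Some remarks on Clarkson's inequality and on distortion

The scalar field $\mathbb K$ is real or complex. We write $p'$ for the index conjugate to $p$, and $\mathbb E$ for the average over all choices of signs. For $1<p\le2$, a seminorm $N$ is *$p$-Clarkson* if
$$\Big(\tfrac12N(x+y)^{p'}+\tfrac12N(x-y)^{p'}\Big)^{1/p'}\le\big(N(x)^p+N(y)^p\big)^{1/p}.\tag{1}$$
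We use the following standard facts. Hilbert space is $2$-Clarkson, and (1) implies the same inequality for smaller $p$. The inequality passes to subspaces, quotients, duals and pointwise limits. By Minkowski's inequality it also passes to $\ell_t$-sums and $L_t$-sums for $p\le t\le p'$. A $p$-Clarkson norm has modulus of convexity at least $(\epsilon/2)^{p'}/p'$ and modulus of smoothness at most $\tau^p/p$. Finally, (1) gives by induction
$$\mathbb E\,N\Big(\sum\pm x_i\Big)\le\Big(\sum N(x_i)^p\Big)^{1/p}.\tag{2}$$

**Proposition 1.** *Let $N_0,N_1$ be equivalent complete norms, with $N_1$ $p$-Clarkson, and let $0<\alpha<1$. There is a $q$-Clarkson norm $N$, where $1/q'=(1-\alpha)/p'$, such that*
$$N(x)\le N_0(x)^\alpha N_1(x)^{1-\alpha},\qquad N^*(f)\le N_0^*(f)^\alpha N_1^*(f)^{1-\alpha}$$
*for all vectors $x$ and functionals $f$. It can be chosen to increase with $N_0$ and $N_1$.*

*Proof.* In the complex case take the interpolation norm $[N_1,N_0]_\alpha$ (see [5], [6]). For any norm, the map $(x,y)\mapsto(x+y,x-y)$ is a contraction from the $\ell_1$-sum to the $\ell_\infty$-sum. Interpolating this with (1) shows that $N$ is $q$-Clarkson. The other assertions are basic properties of the method.

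In the real case complexify each $N_j$ by
$$N_j(x+iy)^2=\frac1\pi\int_0^{2\pi}N_j(x\cos t+y\sin t)^2\,dt.$$
This preserves (1) and the norms of real vectors and of real functionals. Now interpolate and restrict to the real space. ∎

The same interpolation shows that a $\theta$-Hilbertian space is $r$-Clarkson for $r'=2/\theta$.

A *probability vector* will mean a finitely supported nonnegative sequence with sum one. Vectors are *successive* if each support lies to the left of the next. Powers of sequences, and inequalities between them, are taken coordinatewise. We need the distortion theorem of Odell and Schlumprecht [13] in the finite form proved in [16, §§2–3].

**Proposition 2.** *There are numbers $1\ge\epsilon_h\downarrow0$, integers $n_h\uparrow\infty$ and $L(h,m)$, and sets $\mathcal P_h$ and $\mathcal A_{h,m}$ of probability vectors $(h\ge1,\ m\ge2)$ with the following properties.*

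*(a) If $h<h'$, $\mu\in\mathcal P_h$ and $\nu\in\mathcal P_{h'}$, then $\|\mu\|_\infty\le\epsilon_h$ and $\sum_n\sqrt{\mu(n)\nu(n)}\le\epsilon_h$.*

*(b) Among any $L(h,m)$ successive probability vectors there is a set of at least $m$ whose average lies in $\mathcal A_{h,m}$.*

*(c) If $\nu_j\in\mathcal A_{h,m_j}$ are successive and $m_j\to\infty$, then the average of some $n_h$ of them lies in $\mathcal P_h$.*

To read this off from [16], put $n_h=p_h$ in the notation of that paper. Let $\mathcal A_{h,m}$ consist of those $\nu$ with $\|\nu-uv\|_1<8^{-h}$, where $u$ is a positive $(m,2^{-h})$-average in Schlumprecht's space, $v\ge0$ is in the dual ball, and $\operatorname{supp}v\subset\operatorname{supp}u\subset\operatorname{supp}\nu$. Let $\mathcal P_h$ consist of those $\mu$ with $\|\mu-c^2\|_1\le2\cdot8^{-h}$ for some $c\in\mathcal C_h$. Then (b) is Lemma 3.1 there, and (c) follows from Definition 2.3. Since $\|\sqrt\mu-c\|_2^2\le\|\mu-c^2\|_1$, Proposition 2.4 there gives (a) with $\epsilon_h=\min(1,3\cdot2^{-h})$.

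Fix $1<p<2$. Put $\delta_h=\epsilon_h^{1/p'}$ and define
$$|\xi|_h=\sup_{\mu\in\mathcal P_h}\langle\mu^{1/p'},|\xi|\rangle\qquad(\xi\in\ell_p).$$
By (a) and Hölder's inequality,
$$|\xi|_h\le\min(\|\xi\|_p,\delta_h\|\xi\|_1),\qquad|\nu^{1/p}|_h\le\delta_{\min(h,h')}\quad(\nu\in\mathcal P_{h'},\ h'\ne h).\tag{3}$$
If $h_1,\dots,h_d$ are distinct and $d\delta_{h_j}\le1$ for all $j$, then
$$\sum_{j=1}^d|\xi|_{h_j}\le2d^{1/p'}\|\xi\|_p.\tag{4}$$
Indeed, let $\mu_j\in\mathcal P_{h_j}$ and assign each coordinate to one $j$ for which $\mu_j$ is largest there. The assigned parts of the vectors $\mu_j^{1/p'}$ are disjoint, so their sum has $\ell_{p'}$-norm at most $d^{1/p'}$. The rest of $\mu_j$ is bounded by $\sum_{l\neq j}\sqrt{\mu_j\mu_l}$. Hence the rest of $\mu_j^{1/p'}$ has norm at most $d^{1/p'}\max_l\delta_{h_l}$, and (4) follows.

## 3. Some uniformly convex spaces with very few operators

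Let $1<p<2$ and let $B$ be a separable $p$-Clarkson Banach space. We call a sequence $(\beta_n)$ of seminorms on $B$ *admissible* if the following conditions hold.

(A1) For some $\kappa\ge1$, we have $\kappa^{-1}\|x\|_B\le(\sum\beta_n(x)^p)^{1/p}\le\|x\|_B$ for all $x\in B$.

(A2) For each $n$,
$$\lim_{s\to\infty}\ \sup\Big\{s^{-1/p}\,\mathbb E\,\beta_n\Big(\sum_{i=1}^s\pm x_i\Big):\|x_i\|_B\le1\Big\}=0.$$

(A3) Every normalized weakly null sequence in $B$ has a subsequence which dominates the $\ell_p$-basis.

The moduli of the coordinates in $\ell_p$ are the simplest example. We fix $B$, an admissible sequence and $1<q<p$, and we construct a space $X\subset B$.

Put $\gamma_k=2^{-k-1}\kappa^{-1}$. We choose numbers $\alpha_k>0$ and increasing integers $d_k,s_k,t_k$, in the order $\alpha_1,d_1,s_1,t_1,\alpha_2,\dots$. Writing $D_k=3d_k^{1/p'}$ and $M_k=\prod_{l\le k}(1+D_l)$, with $M_0=1$, we require
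$$1/p+2\alpha_1\le1/q,\qquad\alpha_{k+1}\le\alpha_k/2,\qquad t_k^{2\alpha_{k+1}}\le2,\tag{5}$$
$$\gamma_kD_k^{\alpha_k}\ge kM_{k-1},\qquad s_k\ge(3kd_k)^p,\qquad t_k\ge\max_{h\le k}L(h,s_k).\tag{6}$$
We also require the intervals $[s_k,t_k]$ to be disjoint, and each of them to contain some $n_h$.

Let $\Lambda$ be the infinite set of those $h$ for which $n_h$ lies in one of these intervals. Its elements are called *labels*. Let $\mathcal D$ be a countable dense subset of $B^*$. For each $k$ and each finite, possibly empty, sequence $g_1,\dots,g_j$ in $\mathcal D$, choose an infinite set $\Lambda(k;g_1,\dots,g_j)\subset\Lambda$ whose elements satisfy $\delta_h\le d_k^{-2}$. We choose these sets pairwise disjoint. This is a form of the coding in [11].

Given seminorms $\rho_l$ for $l\ge k$, put
$$\|x\|_k=\Big(\|x\|_B^p+\sum_{l\ge k}\rho_l(x)^p\Big)^{1/p}.$$
Let $\Psi_k(x)$ be the sequence $(\beta_1(x),\rho_1(x),\beta_2(x),\rho_2(x),\dots)$, with $\rho_l$ replaced by $0$ for $l<k$. Put
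$$[x]_{k,h}=\max\big(|\Psi_k(x)|_h,\ \delta_h\|x\|_B\big),$$
so that $[x]_{k,h}\le\|x\|_k$.

At *stage* $m$ we set $\rho_k=0$ for $k>m$, and define $\rho_m,\rho_{m-1},\dots,\rho_1$ in that order. Suppose that $\rho_l$ is known for $l>k$. A *$k$-chain* is a sequence $g_1,\dots,g_d$ in $\mathcal D$, with $d\le d_k$, together with labels $h_j\in\Lambda(k;g_1,\dots,g_{j-1})$ such that
$$|g_j(x)|\le[x]_{k+1,h_j}\qquad(x\in B,\ j\le d).$$
Its labels are distinct. Put
$$w_k(x)=\max\Big(\|x\|_{k+1},\ \sup\sum_j|g_j(x)|\Big),$$
where the supremum is over all $k$-chains. By (4), $w_k\le D_k\|\cdot\|_{k+1}$. We define $\rho_k=\gamma_kN$, where $N$ is given by Proposition 1 with $N_0=w_k$, $N_1=\|\cdot\|_{k+1}$ and $\alpha=\alpha_k$.

A downward induction on $k$ shows that these seminorms, and the sets of chains, increase with the stage. From now on the same symbols denote their limits as $m\to\infty$, and a chain means a chain at some stage. We write $\|x\|$, $\Psi(x)$ and $[x]_h$ for $\|x\|_1$, $\Psi_1(x)$ and $[x]_{1,h}$, and we put
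$$X=\{x\in B:\|x\|<\infty\}.$$
The norm dominates $\|\cdot\|_B$ and is lower semicontinuous on $B$, so $X$ is complete. The next estimates are proved at each stage and pass to the limit.

First, for every $k$-chain,
$$\gamma_kD_k^{\alpha_k-1}\sum_j|g_j(x)|\le\rho_k(x)\le\gamma_kw_k(x),\qquad\|x\|\le M_{k-1}\|x\|_k.\tag{7}$$
For the first inequality, note that a unimodular combination of the $g_j$ has dual norm at most $1$ for $w_k$ and at most $D_k$ for $\|\cdot\|_{k+1}$. The other two are immediate.

Next, define $p_k$ by $1/p_k'=(1/p')\prod_{l\ge k}(1-\alpha_l)$. By downward induction, $\rho_k$ and $\|\cdot\|_k$ are $p_k$-Clarkson. Since $1/p_k\le1/p+2\alpha_k$, the space $X$ is $q$-Clarkson, and hence reflexive. It follows that the restrictions of elements of $B^*$ are dense in $X^*$, so $X^*$ is separable. Moreover, let $N$ be either $\|\cdot\|_{k+1}$ or a seminorm $(\sum_{k<l\le n}\rho_l^p)^{1/p}$. Then (2) and (5) give
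$$\mathbb E\,N\Big(\sum_{i=1}^s\pm x_i\Big)\le2s^{1/p}\max_iN(x_i)\qquad(s\le t_k).\tag{8}$$

Finally, put $S_k=\|x\|_B+\sum_n\beta_n(x)+\sum_{l\ge k}\rho_l(x)$. By (3), $[x]_{k+1,h}\le\delta_hS_{k+1}$, so $w_k(x)\le S_{k+1}$. Thus $S_k\le(1+\gamma_k)S_{k+1}$, and
$$\|x\|\le4\kappa\sum_n\beta_n(x).\tag{9}$$

We now study weakly null sequences in $X$.

**Proposition 3.** *Let $(x_i)$ and $(y_i)$ be weakly null sequences in the unit ball of $X$, and let $k\ge1$. There is an infinite set $I$ with the following property. Suppose that $A\subset I$, $s=|A|\in[s_k,t_k]$, and*
$$z=s^{-1/p}\sum_{i\in A}(a_ix_i+b_iy_i),\qquad|a_i|,|b_i|\le1.$$
*Then $\rho_l(z)\le\gamma_l(\|z\|+1/k)$ for $l\le k$, and $\|z\|\le2\|z\|_{k+1}+1$.*

*Proof.* Put $\epsilon=1/(2t_k)$. Call a label $h$ *significant for $i$* if $[x_i]_h>\epsilon$ or $[y_i]_h>\epsilon$. By (4) and the fact that $\delta_h\to0$, the number of such labels is bounded independently of $i$.

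Consider the sequences $(g_1,\dots,g_j)$, $j\le d_k$, for which some $\Lambda(l;g_1,\dots,g_j)$ contains a label significant for $i$. Let $G_i$ be the set of their terms which lie in the unit ball of $X^*$. The coding sets are disjoint, so the cardinalities $|G_i|$ are bounded. Enumerate each $G_i$ and pass to a subsequence along which each entry converges weak$^*$. Since $(x_i)$ and $(y_i)$ are weakly null, a gliding hump argument gives an infinite $I$ with
$$|g(x_{i'})|,\ |g(y_{i'})|\le\epsilon\qquad(g\in G_i,\ \ i,i'\in I,\ \ i\neq i').$$

Let $u=s^{1/p}z$ and take an $l$-chain with $l\le k$. Consider the last term, if there is one, whose label is significant for some $i\in A$. This term has modulus at most $\|u\|$ on $u$. The earlier terms lie in $G_i$, so each has modulus at most $2+2s\epsilon\le3$ on $u$. Each remaining term has modulus at most $2s\epsilon\le1$. Hence $w_l(u)\le\|u\|+3d_k$, and the first assertion follows from (6) and (7). It gives
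$$\|z\|\le\|z\|_{k+1}+\tfrac12(\|z\|+1),$$
which is the second. ∎

The last part of the next proof follows [16, Lemma 5.1].

**Proposition 4.** *Every normalized weakly null sequence $(z_i)$ in $X$ has a subsequence which dominates the $\ell_p$-basis.*

*Proof.* By (A3) we may suppose that $\|z_i\|_B\to0$. We may also suppose that the sequences $(\rho_l(z_i))_l$ converge coordinatewise to some $\omega\in\ell_p$.

Suppose that the convergence is not in norm. Along a subsequence there are $c>0$ and successive finite sets $J_i$ with $\sum_{l\in J_i}\rho_l(z_i)^p\ge c^p$. Choose functionals $f_i$ with $|f_i|^p\le\sum_{l\in J_i}\rho_l^p$ and $f_i(z_i)\ge c$. Then $x\mapsto(f_i(x))$ is a contraction into $\ell_p$. It maps $(z_i)$ to a seminormalized weakly null sequence, and the result follows.

Suppose that the convergence is in norm. Then $\|\omega\|_p=1$, and the set $\{\Psi(z_i)\}$ is relatively compact in $\ell_p$. By (3), for each $\epsilon>0$ only finitely many labels satisfy $\sup_i[z_i]_h>\epsilon$. In an $l$-chain, the functionals which precede the last such label belong to a fixed finite set, and these functionals tend to zero on $(z_i)$. Hence $\limsup_iw_l(z_i)\le1+d_l\epsilon$. It follows that $\omega(l)\le\gamma_l$ for all $l$, which contradicts $\|\omega\|_p=1$. ∎

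Call a sequence *even* if it is supported on the even coordinates, and put $\gamma=(0,\gamma_1,0,\gamma_2,\dots)$. In inequalities between sequences, $o(1)$ denotes a term tending to zero in the norm of $\ell_p$.

**Proposition 5.** *Let $\omega\ge0$ be an even element of $\ell_p$. There are numbers $\eta_k\to0$, depending only on $\omega$, with the following property. Let $(x_i)$ be a weakly null sequence in the unit ball of $X$ with*
$$\Psi(x_i)\le\omega+\xi_i+o(1),$$
*where the $\xi_i\ge0$ are successive. Then for each $k$ there is an infinite set $I$ such that, whenever $A\subset I$ and $s=|A|\in[s_k,t_k]$, some vector $z=s^{-1/p}\sum_{i\in A}\pm x_i$ satisfies*
$$\|z\|\le13,\qquad\Psi(z)\le14\gamma+s^{-1/p}\sum_{i\in A}\xi_i+e,\qquad\|e\|_p\le\eta_k.$$

*Proof.* Let $\tau_k$ be the norm of the part of $\omega$ beyond coordinate $2k$. Choose $n>k$ with $t_k\tau_n\le1/k$, and put $N=(\sum_{k<l\le n}\rho_l^p)^{1/p}$. Take $I$ from Proposition 3. Discard finitely many indices, so that for $i\in I$ the vector $\xi_i$ vanishes on $[1,2n]$ and the error term has norm at most $1/(kt_k)$. Then $N(x_i)\le\tau_k+1/k$.

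By (8) and Markov's inequality there are signs for which
$$\|z\|_{k+1}\le6,\qquad N(z)\le6(\tau_k+1/k).$$
Proposition 3 gives $\|z\|\le13$ and $\rho_l(z)\le14\gamma_l$ for $l\le k$. On the odd coordinates, and on the coordinates beyond $2n$, the triangle inequality bounds $\Psi(z)$ by $s^{-1/p}\sum\xi_i$ with an error of norm at most $2/k$. So we may take $\eta_k=6\tau_k+8/k$. ∎

In the next two propositions $Y$ is a closed subspace of $X$ and $T:Y\to X$ is a contraction. We assume that
$$\inf_i\operatorname{dist}(Tx_i,\mathbb Kx_i)>0\ \text{ for some normalized weakly null sequence }(x_i)\text{ in }Y.\tag{10}$$

**Proposition 6.** *There are $c>0$, a weakly null sequence $(u_i)$ in the unit ball of $Y$, functionals $f_i\in X^*$, successive probability vectors $\mu_i$, and an even $\omega\ge0$ in $\ell_p$ such that $f_i(u_i)=0$, $f_i(Tu_i)=c$, and*
$$\Psi(u_i)\le\omega+(2\mu_i)^{1/p}+o(1),\qquad|f_i(x)|\le\langle(2\mu_i)^{1/p'},\Psi(x)\rangle\quad(x\in X).$$

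*Proof.* By Ramsey's theorem we may assume that, for each $s$ and each choice of signs, the functions
$$(a,b)\mapsto\Big\|\sum_{j=1}^s\pm(ax_{i_j}+bTx_{i_j})\Big\|$$
converge uniformly on bounded sets as $i_1<\dots<i_s$ tend to infinity. For $(a,b)\ne0$ the sequence $(ax_i+bTx_i)$ is seminormalized and weakly null. By Proposition 4, all these limits are therefore at least $c(a,b)s^{1/p}$, for some $c(a,b)>0$.

For each $k$ apply Proposition 3 to $(x_i)$ and $(Tx_i)$. Choose $A_k$ far out in the resulting set, with $|A_k|=s_k$, and put
$$v_k=s_k^{-1/p}\sum_{i\in A_k}\pm x_i.$$
Let $\beta=\sum2^{-n}\beta_n$. By (A2) and (2), $\mathbb E(\beta(v_k)+\beta(Tv_k))\to0$. Using (8) and Markov's inequality, choose the signs so that
$$\|v_k\|_{k+1}\le6,\qquad\beta(v_k)+\beta(Tv_k)\to0.$$
Then $\|v_k\|\le13$. If the sets $A_k$ are far enough out, then $(v_k)$ is weakly null and $\liminf_k\|av_k+bTv_k\|>0$ for each $(a,b)\neq0$. By compactness there is $c_1>0$ such that, for large $k$,
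$$\|av_k+bTv_k\|\ge c_1\qquad\text{whenever }\max(|a|,|b|)=1.$$

Let $v=av_k+bTv_k$ for such a pair, and fix $n$. By Proposition 3 and the choice of signs, the first $n$ coordinates of $\Psi(v)$ have norm at most $(2\kappa)^{-1}\|v\|+o(1)$ as $k\to\infty$, uniformly in $(a,b)$. On the other hand, $\|\Psi(v)\|_p\ge\kappa^{-1}\|v\|$ by (A1). So for large $k$ the part of $\Psi(v)$ beyond $n$ has norm at least $c_1/(3\kappa)$.

We may assume that $\Psi(v_k/13)$ converges coordinatewise. Its limit $\omega$ is even. A gliding hump now gives a subsequence $(u_i)$ of $(v_k/13)$, successive finite intervals $J_i$, and $c>0$ such that
$$\Psi(u_i)\le\omega+\chi_{J_i}\Psi(u_i)+o(1),\qquad\|\chi_{J_i}\Psi(Tu_i-\lambda u_i)\|_p\ge c\quad(\lambda\in\mathbb K).$$
By the Hahn–Banach theorem there is $f_i$, dominated by the seminorm $\|\chi_{J_i}\Psi(\cdot)\|_p$, with $f_i(u_i)=0$ and $f_i(Tu_i)=c$. This seminorm is a finite $\ell_p$-sum of seminorms. Hence $|f_i|\le\langle\xi_i^*,\Psi(\cdot)\rangle$ for some $\xi_i^*\ge0$ supported on $J_i$ with $\|\xi_i^*\|_{p'}\le1$. Finally, choose a probability vector $\mu_i$ on $J_i$ with
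$$2\mu_i\ge\chi_{J_i}\Psi(u_i)^p+(\xi_i^*)^{p'}.\qquad∎$$

**Proposition 7.** *Let $c$ be as in Proposition 6, and let $k\ge1$ and $\eta>0$. For every sufficiently large $h\in\Lambda$ there are $x\in Y$, $\mu\in\mathcal P_h$ and $g\in\mathcal D$ such that*
$$\|x\|\le169,\qquad\Psi(x)\le182\gamma+2\mu^{1/p}+e,\qquad\|e\|_p\le\eta,$$
$$|g(x)|\le\eta,\qquad|g(Tx)|\ge c/5,$$
*and $|g|\le[\cdot]_{k+1,h}$ at some stage of the construction.*

*Proof.* The sequence $(f_i)$ is weak$^*$ null. Passing to a subsequence, we may assume that every $\mu_i$ vanishes on $[1,2k]$ and that
$$\sum_{i\ne j}\big(|f_i(u_j)|+|f_i(Tu_j)|\big)\le\min(\eta,c/2).$$

We average twice. For each $j\ge h$ apply Proposition 5 to $(u_i)$, with $j$ in place of $k$. By Proposition 2(b) and (6), the resulting infinite set contains, as far out as we wish, a set $A_j$ with $|A_j|\in[s_j,t_j]$ such that the average $\nu_j$ of $(\mu_i)_{i\in A_j}$ lies in $\mathcal A_{h,s_j}$. Taking the $A_j$ successive and far enough out, we obtain a weakly null sequence
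$$z_j=|A_j|^{-1/p}\sum_{i\in A_j}\pm u_i$$
with $\|z_j\|\le13$ and $\Psi(z_j)\le14\gamma+(2\nu_j)^{1/p}+o(1)$.

Let $k'$ be the index with $n_h\in[s_{k'},t_{k'}]$. Apply Proposition 5 to $(z_j/13)$ and $k'$, with $\omega=14\gamma/13$. By Proposition 2(c), the resulting infinite set contains $n_h$ indices for which the average $\mu$ of the $\nu_j$ lies in $\mathcal P_h$. The corresponding vector $x=n_h^{-1/p}\sum\pm z_j$ satisfies the first two inequalities, with $\|e\|_p\le13\eta_{k'}$. Since $k'\to\infty$ with $h$, we have $\|e\|_p\le\eta$ for large $h$.

Write $\mu=\sum\lambda_i\mu_i$ and $x=\sum\sigma_i\lambda_i^{1/p}u_i$, where $\sigma_i=\pm1$ and $\sum\lambda_i=1$. Put
$$f=\tfrac12\sum\sigma_i\lambda_i^{1/p'}f_i.$$
Then $|f(x)|\le\eta/2$ and $|f(Tx)|\ge c/4$. Also $|f|\le\langle\mu^{1/p'},\Psi_{k+1}(\cdot)\rangle\le[\cdot]_{k+1,h}$ on $X$.

At each stage the dual ball of $[\cdot]_{k+1,h}$ is a convex subset of $B^*$ with nonempty interior, so its points in $\mathcal D$ are dense in it. These balls increase, and their union norms the limit seminorm. By the bipolar theorem we can approximate $f$ at $x$ and $Tx$ by an element $g\in\mathcal D$ of one of them. ∎

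**Theorem 8.** *Let $1<q<p<2$, and let $(\beta_n)$ be an admissible sequence of seminorms on a separable $p$-Clarkson space $B$. There is a separable $q$-Clarkson space $X$, continuously included in $B$, which contains every $x\in B$ with $\sum\beta_n(x)<\infty$ and which has the scalar-plus-compact property hereditarily.*

*Proof.* In view of (9), only the last assertion remains. Let $T:Y\to X$ be a contraction on an infinite-dimensional closed subspace. We first show that (10) is impossible.

Assume (10). Fix $k$, and put $d=d_k$ and $\eta=d^{-2}$. By Proposition 7, choose successively large labels $h_j\in\Lambda(k;g_1,\dots,g_{j-1})$ and corresponding $x_j\in Y$ and $g_j\in\mathcal D$, for $j\le d$. Then $(g_j)$ is a $k$-chain. Let $x=\sum_{j\le d}\pm x_j$. Since $\mathbb E|g_j(Tx)|\ge|g_j(Tx_j)|$, (7) and (6) give
$$\mathbb E\|Tx\|\ge\frac c5\,\gamma_kD_k^{\alpha_k-1}d\ge\frac c{15}\,kM_{k-1}d^{1/p}.\tag{11}$$

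Now let $(g_i')$ be any $k$-chain, with labels $h_i'$. If $h_i'\neq h_j$, then (3) and the bounds on $\|x_j\|$ and $\Psi(x_j)$ give
$$|g_i'(x_j)|\le[x_j]_{h_i'}\le169d^{-2}.$$
If $h_i'=h_j$, then $i=j$ and $g_l'=g_l$ for all $l<j$. So for every such $j$ except the last we have $|g_j'(x_j)|=|g_j(x_j)|\le d^{-2}$. The last contributes at most $169$. Therefore $\sum_{i,j}|g_i'(x_j)|\le339$, and
$$w_k(x)\le\|x\|_{k+1}+339.$$
By (8), $\mathbb E\|x\|_{k+1}\le338d^{1/p}$. Hence (7) gives
$$\mathbb E\|x\|\le2M_{k-1}\,\mathbb E\,w_k(x)\le1400M_{k-1}d^{1/p}.$$
For large $k$ this contradicts (11).

The rest of the argument is as in [3]. Every normalized weakly null sequence $(x_i)$ in $Y$ now has a subsequence with $Tx_i-\lambda x_i\to0$ for some scalar $\lambda$. Suppose that also $Tx_i'-\lambda'x_i'\to0$ for another such sequence. Choose norming functionals $x_i^*$ for the $x_i$, and thin out $(x_i')$ so that $x_i^*(x_i')\to0$. The sequence $(x_i+x_i')$ is seminormalized and weakly null. So, along a subsequence,
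$$(\lambda-\lambda'')x_i+(\lambda'-\lambda'')x_i'\to0$$
for some $\lambda''$. Applying $x_i^*$ gives $\lambda=\lambda''$, and then $\lambda'=\lambda''$.

Thus a single scalar $\lambda$ serves for all sequences, and $T-\lambda$ maps weakly null sequences to norm null sequences. Since $Y$ is reflexive, $T-\lambda$ is compact. ∎

*Remark.* The norm is interpolated with itself infinitely often. Uniform convexity survives because $\rho_k$ is built only from the $\rho_l$ with $l>k$, so that each loss $\alpha_k$ is incurred once. The same fact gives (8), which makes it unnecessary to estimate the longer chains in the proof of Theorem 8.

## 4. Embeddings of $\theta$-Hilbertian spaces

By a *subquotient* of a space we mean a space isomorphic to a quotient of one of its closed subspaces. When $\mathbb K=\mathbb R$, we regard $\theta$-Hilbertian spaces as real spaces. The letter $C$ denotes constants which may change from line to line.

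**Proposition 9.** *Let $F$ be a separable subquotient of a $\theta$-Hilbertian space, where $0<\theta<1$, and let $1<p<2/(2-\theta)$. There are a separable $p$-Clarkson space $B$, an admissible sequence $(\beta_n)$ on $B$, and a bounded operator $Q:B\to F$ which maps $\{x:\sum\beta_n(x)<\infty\}$ onto $F$.*

*Proof.* Choose $p<r<2/(2-\theta)$. We first find a separable $r$-Clarkson space $W$, a bounded surjection $Q_0:W\to F$, a bounded operator $R:W\to\ell_2$, and $0<t<1$ such that
$$\|Q_0w\|\le C\|w\|^{1-t}\|Rw\|^t\qquad(w\in W).\tag{12}$$

Let $F$ be a subquotient of $\Theta=[U,H]_\theta$. We may assume that $U\cap H$ is dense in $U$ and in $H$. The space $\Theta_0=[U,H]_{2/r'}$ is $r$-Clarkson. Since $2/r'<\theta$, reiteration ([6], [8]) gives $\Theta=[\Theta_0,H]_t$ for some $0<t<1$.

Let $m_0,m_1$ be the restrictions of harmonic measure at $t$ to the two sides of the strip, normalized to be probability measures. Complete the Calderón space of the couple $(\Theta_0,H)$ in the norm of
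$$L_2(m_0;\Theta_0)\oplus_2L_2(m_1;H).$$
The completion is $r$-Clarkson. Let $R$ be its second component. By Calderón's inequality [5, Lemma 4.3.2], evaluation at $t$ extends to a surjection onto $\Theta$ which satisfies (12). Restrict it to the preimage of the given subspace of $\Theta$, and compose with the map onto $F$. Then pass to a separable closed subspace $W$ which still maps onto $F$. As $R(W)$ lies in a separable Hilbert space, this gives (12).

Next we lift $\ell_2$. Give the point $(i,l)$ of $\Omega=\mathbb N\times\{0,1,2,\dots\}$ the mass $2^{-l}$. For $f\in L_p(\Omega)\cap L_{p'}(\Omega)$ put
$$Sf(i)=\sum_l2^{-l/2}f(i,l).$$
Let $a_i$ and $a_i'$ be the $L_p$ and $L_{p'}$ norms of the $i$th row of $f$, and let $\epsilon=1/p-1/2$. The $l$th term has modulus at most $\min(2^{l\epsilon}a_i,2^{-l\epsilon}a_i')$. Hence $|Sf(i)|^2\le Ca_ia_i'$, and Hölder's inequality gives
$$\|Sf\|_2^2\le C\|f\|_p\|f\|_{p'}.\tag{13}$$
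Suppose that $\|\xi\|_2\le1$. When $\xi(i)\ne0$, choose $l$ with $2^{-l-1}<|\xi(i)|^2\le2^{-l}$ and put $f(i,l)=2^{l/2}\xi(i)$. Put $f=0$ elsewhere. Then
$$Sf=\xi,\qquad|f|\le1,\qquad\operatorname{supp}f\text{ has measure at most }2.\tag{14}$$

Let $V$ be the space of pairs $v=(w,f)$ with $w\in W$, $f\in L_p\cap L_{p'}$ and $Rw=Sf$. Put
$$Qv=Q_0w,\qquad N_0(v)=\|f\|_p,\qquad N_1(v)=\big(\|w\|^2+\|f\|_{p'}^2\big)^{1/2}.$$
Both seminorms are $p$-Clarkson. Also $N_1$ has type $r$, since $L_{p'}$ has type $2$. With $b=t/2$, (12) and (13) give
$$\|Qv\|\le CN_0(v)^bN_1(v)^{1-b}.\tag{15}$$
For $j\ge1$ define
$$\psi_j(v)=\inf\Big\{\big(2^{jp/b}N_0(v_0)^p+2^{-jp}N_1(v_1)^p\big)^{1/p}:v=v_0+v_1,\ \ v_0,v_1\in V\Big\},$$
and put
$$\|v\|_B=\Big(N_0(v)^p+\sum_j\psi_j(v)^p\Big)^{1/p}.$$
This is finite, since $\psi_j\le2^{-j}N_1$. Let $B$ be the completion of $V$ modulo the null vectors. It is separable. It is $p$-Clarkson, because each $\psi_j$ is a quotient of an $\ell_p$-sum of $p$-Clarkson seminorms.

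If $v\in V$ and $\|v\|_B<1$, then for each $j$ we can write
$$v=v_0^j+v_1^j,\qquad N_0(v_0^j)\le2^{-j/b},\qquad N_1(v_1^j)\le2^j.\tag{16}$$
By (15) we have $\|Qv_1^1\|\le C$, $\|Q(v_1^{j+1}-v_1^j)\|\le C2^{-jb}$ and $Qv_0^j\to0$. Hence $\|Qv\|\le C$, and $Q$ extends to $B$.

For $n\in\mathbb Z$ put
$$\phi_n(w,f)=2^{-n/p'}\int_0^{2^n}f^*(u)\,du,$$
where $f^*$ is the decreasing rearrangement of $|f|$. These are seminorms, and $(\sum\phi_n^p)^{1/p}$ is equivalent to $N_0$ by Hardy's inequality. Let $(\beta_n)$ enumerate all the $\phi_n$ and $\psi_j$, extended to $B$ and multiplied by one small constant so that (A1) holds.

For each $n$ there is a constant $C_n$ with $\beta_n\le C_n\min(N_0,N_1)$ on $V$. Take $v_1,\dots,v_s\in V$ with $\|v_i\|_B<1$, and split each of them as in (16). Then
$$\mathbb E\,\beta_n\Big(\sum_{i=1}^s\pm v_i\Big)\le C_n\big(2^{-j/b}s^{1/p}+C2^js^{1/r}\big).$$
Since $r>p$ and $j$ is arbitrary, (A2) follows.

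For (A3), note that $B$ is a subspace of the $\ell_p$-sum of $L_p(\Omega)$ and the spaces defined by the $\psi_j$. Let $(x_i)$ be normalized and weakly null in $B$. Suppose first that its component in $L_p(\Omega)$ is not norm null. As $L_p(\Omega)$ is isometric to $\ell_p$, a subsequence dominates the $\ell_p$-basis. Otherwise $\psi_j(x_i)\le2^{j/b}N_0(x_i)\to0$ for each $j$. A gliding hump then gives a subsequence equivalent to the $\ell_p$-basis.

Finally, let $w\in W$ with $\|Rw\|_2\le1$. Choose $f$ as in (14) for $\xi=Rw$, and put $v=(w,f)$. Then $Qv=Q_0w$ and
$$\phi_n(v)\le2^{-n/p'}\min(2^n,2),\qquad\psi_j(v)\le2^{-j}N_1(v).$$
So $\sum\beta_n(v)<\infty$. Since $Q_0$ is onto, the proof is complete. ∎

**Theorem 10.** *Let $E$ be a separable real or complex subquotient of a $\theta$-Hilbertian space, where $0<\theta<1$, and let $1<q<2/(2-\theta)$. There are separable Banach spaces $X$ and $Z$ over the same field such that:*

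*(1) $E$ is isomorphic to a quotient of $X$, and $X$ has the scalar-plus-compact property hereditarily.*

*(2) $E$ is isomorphic to a subspace of $Z$, and $Z$ and all its quotients have the scalar-plus-compact property.*

*(3) Both spaces are $q$-Clarkson. In particular, they have modulus of convexity at least $(\epsilon/2)^{q'}/q'$ and modulus of smoothness at most $\tau^q/q$.*

*Proof.* Choose $q<p<2/(2-\theta)$. Apply Proposition 9 to $E$, and then apply Theorem 8 to the resulting space $B$. The restriction of $Q$ to $X$ is bounded and onto $E$. This gives (1).

By the duality theorem ([5], [6]), $E^*$ is also a separable subquotient of a $\theta$-Hilbertian space. Let $X_1$ be the space given by (1) for $E^*$, and put $Z=X_1^*$. Then $Z$ is $q$-Clarkson and contains a copy of $E^{**}=E$. The dual of a quotient of $Z$ is a subspace of $X_1$. So the adjoint of any operator on that quotient is a scalar plus a compact operator, and by Schauder's theorem the same holds for the operator itself. ∎

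*Remark.* For $E=\ell_2$ any $q<2$ is allowed. Thus for each $\epsilon>0$, Hilbert space embeds into a space of type $2-\epsilon$ and cotype $2+\epsilon$ with the scalar-plus-compact property. Type $2$ cannot be reached. By Maurey's extension theorem [12] the copy of $\ell_2$ would then be complemented, and $Z$ would be decomposable.

*Remark.* We do not know whether every separable super-reflexive space embeds into a super-reflexive space with the scalar-plus-compact property. The proof of Proposition 9 cannot cover them all. Since $W$ is uniformly convex, the lifting of minimal norm is uniformly continuous on bounded sets. Composing it with $R$ and using (12), we obtain a uniform embedding of the unit sphere of $F$ into Hilbert space. By [17] there is a super-reflexive space which admits no such embedding.
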